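\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\epsilon}

\title[Divergence sets of the periodic Schr\"odinger equation]{Divergence sets of the periodic Schr\"odinger equation and translates of rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the set on which a solution of the Schr\"odinger equation on $\T^d$ with data in $H^s$ fails to converge to its data. We determine the largest possible Hausdorff dimension of this set for every $s$ when $d\geq2$, and for $s>1/3$ when $d=1$. We also prove almost everywhere convergence on the circle for $s>9/28$, below the exponent $1/3$ given by the Strichartz estimate. The examples are data on which a whole packet of rational times acts by translations. The upper bounds on the circle come from an analysis of simultaneous cusp excursions along an expanding horocycle.
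\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A solution of the Schr\"odinger equation with square integrable data tends to its data in norm as time tends to zero. Pointwise convergence is more delicate, because the solution may concentrate near different points at different times. One expects that the smoother the data, the fewer the points at which this can happen infinitely often.

On $\R^d$, Carleson \cite{Car80} asked how much Sobolev regularity guarantees convergence almost everywhere. The critical exponent is $\frac{d}{2(d+1)}$, by \cite{Car80,DK82} for $d=1$ and by \cite{Bou16,DGL17,DZ19} for $d\geq2$. Sj\"ogren and Sj\"olin \cite{SS89} began the study of the finer question of the Hausdorff dimension of the divergence set.

On the torus, solutions do not disperse, and both questions become arithmetic. Moyua and Vega \cite{MV08} proved almost everywhere convergence on the circle for $s>1/3$. The sufficient condition $s>\frac{d}{d+2}$ holds in all dimensions \cite{WZ19,CLS21}. Compaan, Luc\`a and Staffilani \cite{CLS21} showed that $s\geq\frac{d}{2(d+1)}$ is necessary, and Miao, Yuan and Zhao \cite{MYZ23} conjectured that this is the true threshold. The corresponding maximal estimate is known for Weyl sums \cite{Bar22,Bak21,MYZ23}. For general data on the circle, Demeter \cite{Dem} obtained level set estimates beyond the Strichartz bound in a restricted range.

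The examples in this paper resemble a construction that Burrin, Shapira and Yu \cite{BSY22} introduced to study translates of rational points on closed horocycles.

\subsection{Context of the present paper}
Let $\T^d=\R^d/\Z^d$ and $e(z)=e^{2\pi iz}$. For a trigonometric polynomial $\varphi$ put
$$U_t\varphi(x)=\sum_{n\in\Z^d}\widehat\varphi(n)\,e(n\cdot x+|n|^2t).$$
Write $f\in H^s(\T^d)$ as $\sum_{k\geq0}f_k$, where $f_0$ carries the frequencies $|n|\leq1$ and $f_k$ the frequencies $2^{k-1}<|n|\leq2^k$. The solution with data $f$ is
\begin{equation}\label{equ:series}
u(x,t)=\sum_{k\geq0}U_tf_k(x),
\end{equation}
wherever the series converges. Call $x$ a \emph{point of convergence} if the series converges for all small $t\geq0$ and $u(x,t)\to u(x,0)$ as $t\to0^+$. The remaining points form the \emph{divergence set} $\cD(f)$. The problem is to compute
$$\alpha_d(s):=\sup_{f\in H^s(\T^d)}\dim_H\cD(f),\qquad 0<s<d/2.$$
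Eceizabarrena and Luc\`a \cite{EL22}, who sum the Fourier series in a slightly different way, proved
\begin{equation}\label{equ:EL}
\min\left\{d,\tfrac{d+1}{d}(d-2s)\right\}\leq\alpha_d(s)\leq\min\left\{d,\tfrac{d+2}{d}(d-2s)\right\}.
\end{equation}
They left open the gap between these bounds.

\subsection{Statements of the results}
In dimension two and higher, it is the upper bound in \eqref{equ:EL} that is sharp.

\begin{Thm}\label{thm:high}
Let $d\geq2$ and $0<s<d/2$. Then
$$\alpha_d(s)=\min\left\{d,\tfrac{d+2}{d}(d-2s)\right\}.$$
If $s<\frac{d}{d+2}$, there is $f\in H^s(\T^d)$ for which $\cD(f)$ has full Lebesgue measure.
\end{Thm}

On the circle the answer is different: for $s>1/3$ it is the lower bound that is sharp.

\begin{Thm}\label{thm:one}
Let $d=1$.
\begin{enumerate}
\item If $1/3<s<1/2$, then $\alpha_1(s)=2-4s$.
\item If $9/28<s\leq1/3$, then $2-4s\leq\alpha_1(s)\leq4-\frac{28}{3}s<1$.
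\end{enumerate}
In particular, $u(x,t)\to f(x)$ almost everywhere whenever $f\in H^s(\T)$ and $s>9/28$.
\end{Thm}

The upper bounds come from a level set estimate. Let $\cN_d(N,\lambda)$ be the largest size of a $1/N$-separated set of points $x\in\T^d$ with $\sup_t|U_t\varphi(x)|\geq\lambda$. Here $\varphi$ ranges over functions with $\|\varphi\|_2\leq1$ and frequencies in $|n|\leq N$.

\begin{Thm}\label{thm:level}
For every $\e>0$ and $\lambda>0$,
$$\cN_1(N,\lambda)\ll_\e N^\e\left(N^2\lambda^{-4}+N^4\lambda^{-28/3}\right).$$
If $\lambda\geq N^{1/3+\e}$, then $\cN_1(N,\lambda)\ll_\e N^{2+\e}\lambda^{-4}$.
\end{Thm}

\begin{rmk}
We do not determine $\alpha_1(s)$ for $1/4<s\leq1/3$, and we do not decide whether $1/4$ is the threshold on the circle. Nor do we treat almost everywhere convergence at the endpoint $s=\frac{d}{d+2}$ when $d\geq2$.
\end{rmk}

\subsection{Discussion of the results}
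The paper \cite{BSY22} considers the $n$ points $x+\frac jn+iy$ on the modular surface. Its key observation is that translation by $1/n$ acts on a suitable congruence cover and permutes the cusp neighborhoods there. A single arithmetic coincidence therefore sends all $n$ points into the cusp. These coincidences are rare, but their measures have a divergent sum. Placed at widely separated scales, they occur infinitely often for almost every $x$.

The kernel of $U_t$ at frequency $N$ is a theta function along a closed horocycle of height $N^{-2}$, and it can be large only where the horocycle enters the cusp. Our examples resemble the construction above. We use a coset of a sublattice of $\Z^d$, on which every operator $U_{a/p^2}$ acts as a translation. These operators permute a family of peaks, so one choice of data peaks at all the times $a/p^2$. For $d\geq2$ the $p^2$ translations can be made to produce disjoint sets of peaks. We then separate scales and sum a harmonic series, as in \cite{BSY22}. The sublattices come from isotropic vectors modulo $p$, which are also a source of examples for the restriction problem over finite fields \cite{MT04}.

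Theorem \ref{thm:level} goes in the converse direction. Many large values force many differences of times to lie in the cusp at once. We show that the times are then close to translates of rational points, in the sense that the approximating fractions add up to zero around triangles. For $\lambda\geq N^{1/3+\e}$ this holds for every triangle. Below that level we bound the contribution of the triangles for which it fails. The starting point is the Hal\'asz--Montgomery method \cite{Mon71}, and Lemma \ref{lem:sieve} is a form of Bourgain's divisor argument \cite{Bou93}. Graphs of rational differences appear in \cite{Dem}, and sums over triangles in \cite{GM}.

We have some recollection of recent announcements of counterexamples to the conjecture of \cite{MYZ23} in higher dimensions, but have not been able to consult them. We therefore claim no priority for the last assertion of Theorem \ref{thm:high}.

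\subsection*{Structure of the paper}
Section \ref{sec:pre} contains the preliminary estimates. In Section \ref{sec:neg} we construct the examples and prove Theorem \ref{thm:high}. In Section \ref{sec:cusp} we prove Theorem \ref{thm:level} and deduce Theorem \ref{thm:one}.

\subsection*{Notation}
Implied constants may depend on $d$. We write $X\lesssim Y$ if $X\ll_\eta N^\eta Y$ for every $\eta>0$. The distance from $y\in\R$ to $\Z$ is $\|y\|$, and $|E|$ is the Lebesgue measure of $E$. Throughout, $L=\log N$.

\section{Preliminaries}\label{sec:pre}

\subsection{Sampling and the Strichartz estimate}

\begin{Lem}\label{lem:sample}
Let $\varphi$ have frequencies in $|n|\leq N$, let the points $x_i\in\T^d$ be $1/N$-separated, and let $t_i\in\R$ and $r\geq1$. Then
$$\sum_i|\varphi(x_i)|^2\ll N^d\|\varphi\|_2^2,\qquad \sum_i|U_{t_i}\varphi(x_i)|^r\ll_r N^{d+2}\int_{\T^{d+1}}|U_t\varphi(x)|^r\,dx\,dt.$$
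\end{Lem}

\begin{proof}
Fix a Schwartz function $\phi$ on $\R^{d+1}$ with $\widehat\phi=1$ on $[-1,1]^{d+1}$. Let $\Phi$ be the periodization of $N^{d+2}\phi(Nx,N^2t)$. The function $F(x,t)=U_t\varphi(x)$ satisfies $F=F*\Phi$, so $|F|^r\ll_r|F|^r*|\Phi|$. By separation, $\sum_i|\Phi(x_i-x,t_i-t)|\ll N^{d+2}$. This gives the second estimate. The first is proved in the same way, without the variable $t$.
\end{proof}

Bourgain and Demeter \cite{BD15} proved that for such $\varphi$ and $r=2(d+2)/d$, the norm of $U_t\varphi$ in $L^r(\T^{d+1})$ is $\lesssim\|\varphi\|_2$. With Lemma \ref{lem:sample} this gives
\begin{equation}\label{equ:strich}
\cN_d(N,\lambda)\lesssim N^{d+2}\lambda^{-2(d+2)/d}.
\end{equation}

\subsection{Hausdorff dimension}
We will use the following standard fact. If $Z_k$ is covered by $O(2^{k\beta})$ balls of radius $2^{-k}$, with $\beta\geq0$, then $\dim_H\limsup Z_k\leq\beta$.

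\begin{Lem}\label{lem:upper}
If $\sigma<s$, $\beta\geq0$ and $\cN_d(N,N^\sigma)\ll N^\beta$ for all $N$, then $\alpha_d(s)\leq\beta$.
\end{Lem}

\begin{proof}
Let $f\in H^s$, and let $Z_k$ be the set where $\sup_t|U_tf_k|>2^{k\sigma}\|f_k\|_2$. A maximal separated subset shows that $Z_k$ is covered by $O(2^{k\beta})$ balls of radius $2^{-k}$. If $x\notin\limsup Z_k$, then $\sup_t|U_tf_k(x)|\ll2^{-k(s-\sigma)}$ for large $k$. So \eqref{equ:series} converges uniformly in $t$, and $x\notin\cD(f)$.
\end{proof}

For lower bounds we use the mass transference principle.

\begin{Thm}[{\cite{BV06}}]\label{thm:mtp}
Let $0<\alpha<d$, and let $B(x_i,r_i)$ be balls in $\T^d$ with $r_i\to0$. If $\limsup B(x_i,r_i^{\alpha/d})$ has full Lebesgue measure, then $\limsup B(x_i,r_i)$ has infinite $\alpha$-dimensional Hausdorff measure.
\end{Thm}

\subsection{Two counting lemmas}
For $0<\eta\leq1/2$, the Fej\'er kernel provides coefficients $0\leq c_j\leq1$ such that
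\begin{equation}\label{equ:fejer}
\mathbf 1_{\|y\|\leq\eta}\ll\eta\sum_{|j|\leq1/\eta}c_je(jy)\qquad(y\in\R),
\end{equation}
where the right-hand side is nonnegative.

\begin{Lem}\label{lem:sieve}
Let $1\leq H\leq M/2$, let the points $\theta_i\in\T$ be $1/M$-separated, and let $w_i\geq0$. Let $\mathcal P$ be the set of pairs $(i,j)$ such that $\|q(\theta_i-\theta_j)\|\leq H/M$ for some integer $1\leq q\leq H$. Then
$$\sum_{(i,j)\in\mathcal P}w_iw_j\ll_\e HM^\e\sum_iw_i^2+\frac{H^2}{M}\Big(\sum_iw_i\Big)^2.$$
\end{Lem}

\begin{proof}
Put $F(n)=\sum_iw_ie(n\theta_i)$. By \eqref{equ:fejer} the left-hand side is
$$\ll\frac HM\sum_{q\leq H}\sum_{|j|\leq M/H}|F(jq)|^2.$$
The terms with $j=0$ give the second term of the bound. Each $n$ with $0<|n|\leq M$ arises $O_\e(M^\e)$ times as $jq$. Finally, $\sum_{|n|\leq M}|F(n)|^2\ll M\sum_iw_i^2$, by the dual of the first estimate in Lemma \ref{lem:sample}.
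\end{proof}

\begin{Lem}\label{lem:bohr}
Let $N$ be large and $r\leq3$. For $1\leq k\leq r$ let $q_k$ be an integer with $1\leq q_k\leq H_k\leq N^{3/4}$, let $y_k\in\R$, and put $R_k=N/H_k$. Let $Z\subset\T$ be a $1/N$-separated set such that
$$\|q_k(x-y_k)\|\leq LH_k/N\qquad(x\in Z,\ 1\leq k\leq r).$$
For $r\geq2$ put $\gamma=\gcd(q_1,q_2)\min\{H_1/q_1,H_2/q_2\}$.
\begin{enumerate}
\item If $r=1$, then $\#Z\lesssim H_1$.
\item If $r=2$, then $\#Z\lesssim H_1H_2/N+\gamma$.
\item Let $r=3$ and $0<\mu\leq1$. Suppose that $q_3\nmid j_1q_1+j_2q_2$ whenever $(j_1,j_2)\neq(0,0)$, $|j_1|\leq\mu R_1$ and $|j_2|\leq\mu R_2$. Then $\#Z\lesssim H_1H_2H_3/(\mu N^2)+\gamma$.
\end{enumerate}
\end{Lem}

\begin{proof}
The intervals of length $1/N$ centered at the points of $Z$ do not overlap, and on them $\|q_k(x-y_k)\|\leq2LH_k/N$. Applying \eqref{equ:fejer} for each $k$ and integrating gives
$$\#Z\lesssim\frac{N\,\#\mathcal J}{R_1\cdots R_r},\qquad \mathcal J:=\Big\{j\in\Z^r:|j_k|\leq R_k,\ \sum_kj_kq_k=0\Big\}.$$
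For $r=1$ we have $\mathcal J=\{0\}$. For $r\geq2$ let $g=\gcd(q_1,q_2)$. When $r=2$, the set $\mathcal J$ consists of multiples of $(q_2,-q_1)/g$. Hence $\#\mathcal J\leq1+2g\min\{R_1/q_2,R_2/q_1\}$, which gives (2).

Let $r=3$. If $\mathcal J$ lies on a line, the hypothesis shows that $\#\mathcal J\leq3/\mu$. This gives the first term in (3). Otherwise, project $\mathcal J$ to the coordinates $(j_2,j_3)$. The projection is injective, and its image lies in a lattice of index $q_1/\gcd(q_1,q_2,q_3)\geq q_1/g$. A centered rectangle containing two independent points of a lattice contains $O(\text{area}/\text{covolume})$ of its points. So $\#\mathcal J\ll R_2R_3g/q_1$, and $\#Z\lesssim gH_1/q_1$. By symmetry we also have $\#Z\lesssim gH_2/q_2$.
\end{proof}

\section{Negative results: rational times acting by translations}\label{sec:neg}

In this section $p\equiv1\pmod4$ is a prime. We put
$$(m,D)=(p,2)\ \text{ if }d=1,\qquad (m,D)=(p^2,d+2)\ \text{ if }d\geq2.$$
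In both cases $p^dm=p^D$.

\subsection{A sublattice and a coset}
Write $p=\varpi\overline\varpi$ in $\Z[i]$. Let $r=\lfloor d/2\rfloor$, identify $\Z^d$ with $\Z[i]^r\oplus\Z^{d-2r}$, and set
$$\Lambda:=(\varpi^2\Z[i])^r\oplus(p\Z)^{d-2r}.$$
This is a rotated copy of $p\Z^d$. So $p^2$ divides $|\ell|^2$ for every $\ell\in\Lambda$, and the dual lattice is $\Lambda^*=p^{-2}\Lambda\supset\Z^d$.

\begin{Lem}\label{lem:coset}
There is $\nu\in\Z^d$ such that the points
\begin{equation}\label{equ:peaks}
y-2a\nu/p^2\qquad(y\in\Lambda^*,\ 1\leq a\leq m)
\end{equation}
are distinct and lie at mutual distances at least $p^{-D/d}/10$.
\end{Lem}

\begin{proof}
For $d=1$ take $\nu=1$. Let $d\geq2$ and $R=p^{1-2/d}/10$. Distinct points with the same $a$ are at distance at least $1/p$. So it suffices to find $\nu$ such that no class $2a\nu+\Lambda$ with $0<a<p^2$ contains a vector $z$ with $|z|\leq R$.

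Choose $\nu$ uniformly at random in
$$G=\Z^d/\Lambda\cong(\Z/p^2\Z)^r\times(\Z/p\Z)^{d-2r}.$$
The vector $z=0$ occurs only if $p\nu=0$ in $G$, which has probability $p^{-r}$.

If $p\nmid a$, then $2a\nu$ is uniform in $G$. There are at most $(3R)^d$ nonzero integer vectors with $|z|\leq R$. These values of $a$ therefore contribute a probability of at most $p^2(3R)^dp^{-d}=(3/10)^d$.

If $p\mid a$, then $2a\nu$ is uniform in $pG=(\Lambda+p\Z^d)/\Lambda$, a group of order $p^r$. Every $z\in\Lambda+p\Z^d$ satisfies $p\mid|z|^2$, so this lattice is $\sqrt p$-separated. It has at most $(3R/\sqrt p)^d$ nonzero vectors with $|z|\leq R$. These values of $a$ contribute at most
$$p\cdot(3R/\sqrt p)^dp^{-r}=(3/10)^dp^{d/2-1-r}\leq(3/10)^d.$$
The three probabilities add up to less than one.
\end{proof}

\begin{Lem}\label{lem:data}
Let $N\geq8\sqrt d\,p$. There is $\varphi$ with $\|\varphi\|_2=1$ and frequencies in $N/2<|n|\leq N$ such that
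$$|U_{a/p^2}\varphi(x)|\gg(N/p)^{d/2}$$
whenever $x$ is within $1/N$ of $y-2a\nu/p^2$, with $y\in\Lambda^*$ and $a\in\Z$.
\end{Lem}

\begin{proof}
Choose $n_0\in\nu+\Lambda$ with $\big||n_0|-3N/4\big|\leq\sqrt d\,p/2$. Let $\mathcal S=\{\ell\in\Lambda:|\ell|\leq N/8\}$, so that $\#\mathcal S\asymp(N/p)^d$. Put
$$\varphi(x)=(\#\mathcal S)^{-1/2}\sum_{\ell\in\mathcal S}e((n_0+\ell)\cdot x).$$
Since $|n_0+\ell|^2\equiv|n_0|^2+2\nu\cdot\ell\pmod{p^2}$, we have
$$|U_{a/p^2}\varphi(x)|=(\#\mathcal S)^{-1/2}\Big|\sum_{\ell\in\mathcal S}e\big(\ell\cdot(x+2a\nu/p^2)\big)\Big|.$$
For the stated $x$ every phase is within $1/8$ of an integer. So every term has real part at least $1/\sqrt2$.
\end{proof}

\subsection{Separating the scales}

\begin{Thm}\label{thm:lower}
Let $0<\alpha\leq d$ and $0<s<\sigma:=\frac d2(1-\frac\alpha D)$. There are $f\in H^s(\T^d)$ and a set $F\subset\T^d$ with $\dim_HF\geq\alpha$, of full measure if $\alpha=d$, with the following property. For each $x\in F$ there is a sequence of times $t\to0^+$ at which \eqref{equ:series} converges absolutely and along which $|u(x,t)|\to\infty$.
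\end{Thm}

\begin{proof}
Since $d-2\sigma=d\alpha/D<\alpha$, we can fix $s'\in(s,\sigma)$ with $d-2s'<\alpha$. We will choose large primes $p_1<p_2<\cdots$ inductively, and we attach an index $j$ to the objects built from $p_j$. Let $N_j$ be the power of two with $N_j\leq p_j^{D/\alpha}<2N_j$. As $D>\alpha$, Lemma \ref{lem:data} applies. It gives a function $\varphi_j$ whose peaks have height $\gg N_j^\sigma$.

Let $P_j\subset\T^d$ be the set of points \eqref{equ:peaks} with $1\leq a\leq m_j/j$. The corresponding times $a/p_j^2$ are at most $1/j$. Let $E_j$ be the union of the open balls of radius $p_j^{-D/d}/20$ about these points. By Lemma \ref{lem:coset} the balls are disjoint, so $|E_j|\asymp1/j$.

The set $E_j$ is invariant under $\Lambda_j^*$, a cubic lattice of side $1/p_j$. Hence $|B\cap E_j|/|E_j|\to|B|$ as $p_j\to\infty$, for any fixed Jordan measurable set $B$. We take $p_j$ so large that
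\begin{equation}\label{equ:indep}
|B\cap E_j|\geq\tfrac12|B||E_j|\quad\text{for }B=\T^d\setminus(E_i\cup\dots\cup E_{j-1}),\ 1\leq i<j,
\end{equation}
and also
\begin{equation}\label{equ:growth}
j+\sum_{i<j}\big(p_i^2+\|\widehat\varphi_i\|_{\ell^1}\big)\leq\log N_j.
\end{equation}
Then $f=\sum_jN_j^{-s'}\varphi_j$ lies in $H^s$.

By \eqref{equ:indep}, the complement of $\bigcup_{j\geq i}E_j$ has measure at most $\prod_{j\geq i}(1-\frac12|E_j|)=0$. So $\limsup E_j$ has full measure. Let $F_0$ be the set of points that are within $1/N_j$ of $P_j$ for infinitely many $j$. We have $N_j^{-\alpha/d}\geq p_j^{-D/d}$. So $F_0$ has full measure if $\alpha=d$, and $\dim_HF_0\geq\alpha$ otherwise, by Theorem \ref{thm:mtp}.

It remains to control the other terms of the series. Let $Z_j$ be the set where $|U_t\varphi_j|>N_j^{s'}/j^2$ for some $t\in\bigcup_{i<j}p_i^{-2}\Z$. By \eqref{equ:growth} there are at most $\log N_j$ such times modulo one. By the first estimate of Lemma \ref{lem:sample}, $Z_j$ is covered by $O(N_j^{d-2s'}(\log N_j)^5)$ balls of radius $1/N_j$. Hence $\dim_H\limsup Z_j\leq d-2s'<\alpha$, and the set $F=F_0\setminus\limsup Z_j$ has the required size.

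Let $x\in F$. For infinitely many $j$ there is $t\in p_j^{-2}\Z\cap(0,1/j]$ such that the $j$-th term of the series has size $\gg N_j^{\sigma-s'}$ at $(x,t)$. The earlier terms contribute at most $\log N_j$, by \eqref{equ:growth}. For large $j$ the later terms contribute at most $\sum_ii^{-2}$ in absolute value. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
Theorem \ref{thm:lower} with $D=d+2$ gives the lower bound. Its case $\alpha=d$ gives the last assertion. The upper bound follows from \eqref{equ:strich} and Lemma \ref{lem:upper}, on letting $\sigma$ increase to $s$.
\end{proof}

\section{Positive results: simultaneous cusp excursions}\label{sec:cusp}

Now let $d=1$ and let $N$ be large. Fix $\varphi$ with $\|\varphi\|_2\leq1$ and frequencies in $|n|\leq N$. Let $(x_i)_{i\in A}$ be a nonempty family of real numbers, $1/N$-separated modulo one, with $\sup_t|U_t\varphi(x_i)|\geq\lambda$. Then $\#A\leq N$ and $\lambda\leq\sqrt{3N}$.

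As a function of $t$, $U_t\varphi(x_i)$ is a trigonometric polynomial of degree at most $N^2$. By Bernstein's inequality there are times
$$t_i\in\tfrac1{10N^2}\Z\cap[0,1)\qquad\text{with}\qquad|U_{t_i}\varphi(x_i)|\geq\lambda/2.$$
Put $z_i=(x_i,t_i)$ and
$$Q:=C_1N^2\lambda^{-4},\qquad W:=\#A/Q,$$
where $C_1$ is a large absolute constant; thus $Q\geq1$. If $Q>N^{5/7}$, then $\#A\leq N\leq Q^{7/3}N^{-2/3}$, which is the bound we want. So we assume from now on that
\begin{equation}\label{equ:range}
Q\leq N^{5/7}.
\end{equation}

\subsection{The graph of excursions}
Call $i,j\in A$ \emph{adjacent} if there are integers $q\geq1$, $a$ and $b$, with $\gcd(a,q)=1$, such that
$$h:=\max\{q,\ N^2|q(t_i-t_j)-a|\}\leq Q,\qquad|q(x_i-x_j)-b|\leq Lh/N.$$
By \eqref{equ:range} these integers are unique, and we denote the data by $q_{ij},a_{ij},b_{ij},h_{ij}$. Note that $q_{ij}$, $a_{ij}$ and $h_{ij}$ are determined by $t_i-t_j$. Put $\kappa_{ij}=h_{ij}^{-1/2}$ if $i$ and $j$ are adjacent, and $\kappa_{ij}=0$ otherwise. Then $\kappa$ is symmetric and $\kappa_{ii}=1$. Geometrically, the point $t_i-t_j+\sqrt{-1}\,N^{-2}$ lies at height $\asymp N^2/h_{ij}^2$ in the cusp of the modular surface.

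\begin{Prop}\label{prop:large}
For all $w_i\geq0$,
$$\sum_{i,j\in A}\kappa_{ij}w_iw_j\geq Q^{-1/2}\Big(\sum_{i\in A}w_i\Big)^2.$$
\end{Prop}

\begin{proof}
Consider the theta function $K(x,t)=\sum_ne^{-\pi n^2/N^2}e(nx+n^2t)$. By Dirichlet's theorem there are coprime $a,q$ with $q\leq N$ and $|qt-a|\leq1/N$. Put $h=\max\{q,N^2|qt-a|\}\leq N$ and $\zeta=N^{-2}-2\sqrt{-1}\,(t-a/q)$. Poisson summation gives
$$K(x,t)=\frac1{q\sqrt\zeta}\sum_{b\in\Z}\Big(\sum_{n\bmod q}e\Big(\frac{an^2+bn}q\Big)\Big)e^{-\pi(x-b/q)^2/\zeta}.$$
The Gauss sums have modulus at most $\sqrt{2q}$. We also have $h\leq qN^2|\zeta|\leq3h$ and $\operatorname{Re}(1/\zeta)=N^{-2}|\zeta|^{-2}$. Therefore
$$|K(x,t)|\ll Nh^{-1/2}\exp\big(-N^2\|qx\|^2/(9h^2)\big).$$
It follows that $|K(z_i-z_j)|\leq C_0N(\kappa_{ij}+Q^{-1/2})$, with $C_0$ absolute.

Choose $|\omega_i|=1$ so that $\omega_iU_{t_i}\varphi(x_i)>0$. By the Cauchy--Schwarz inequality,
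$$\frac{\lambda^2}4\Big(\sum_iw_i\Big)^2\leq\sum_{|n|\leq N}\Big|\sum_iw_i\omega_ie(nx_i+n^2t_i)\Big|^2\leq e^\pi\sum_{i,j}w_iw_j|K(z_i-z_j)|.$$
Since $\lambda^2=\sqrt{C_1}\,NQ^{-1/2}$, the proposition holds once $\sqrt{C_1}\geq8e^\pi C_0$.
\end{proof}

We record three consequences of the definitions and of this proposition.

\begin{Lem}\label{lem:basic}
\begin{enumerate}
\item For $j\in A$, $q\geq1$ and $1\leq H\leq Q$, the sum of $\kappa_{jl}$ over the neighbors $l$ of $j$ with $q_{jl}=q$ and $h_{jl}\leq H$ is $\lesssim H^{1/2}$.
\item The number $T$ of distinct times $t_i$ satisfies $T\lesssim Q$.
\item The set $A_1=\{j\in A:\sum_{l\in A}\kappa_{jl}\geq\frac12Q^{1/2}W\}$ contains at least half of $A$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (1) follows from Lemma \ref{lem:bohr}(1), after splitting the range of $h_{jl}$ dyadically.

For (2), apply Proposition \ref{prop:large} to a set containing one index for each time. Bound the number of pairs with $h_{ij}\leq H$ by Lemma \ref{lem:sieve}, with $M=10N^2$ and with $10H$ in place of $H$. Summing over dyadic $H$ gives
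$$Q^{-1/2}T^2\lesssim Q^{1/2}T+Q^{3/2}N^{-2}T^2.$$
By \eqref{equ:range} the last term can be absorbed into the left-hand side.

For (3), apply Proposition \ref{prop:large} to the indicator of $B=A\setminus A_1$. This gives $Q^{-1/2}(\#B)^2\leq\frac12Q^{-1/2}\#A\,\#B$.
\end{proof}

\subsection{Triangles}
Put
$$S=\sum_{i,j\in A_1}\kappa_{ij},\qquad\Sigma=\sum_{v,i,j\in A_1}\kappa_{vi}\kappa_{ij}\kappa_{jv}.$$
Apply Proposition \ref{prop:large} to the weights $w_i=\kappa_{vi}$ on $A_1$, and then to the indicator of $A_1$. With the Cauchy--Schwarz inequality this gives
\begin{equation}\label{equ:lowerSigma}
\Sigma\geq Q^{-1/2}\sum_{v\in A_1}\Big(\sum_{i\in A_1}\kappa_{vi}\Big)^2\geq\frac{Q^{-1/2}S^2}{\#A_1}\geq\frac{S\,\#A_1}{Q}\geq\frac12WS.
\end{equation}
We will bound $W$ by estimating $\Sigma$ from above.

A \emph{triangle} is a triple $(v,i,j)$ of pairwise adjacent indices in $A_1$, not necessarily distinct. We label its sides $z_v-z_i$, $z_j-z_v$ and $z_i-z_j$ by $0$, $1$ and $2$, and write $q_k,a_k,b_k,h_k$ for the data of side $k$. Put $B_k=h_k/q_k\geq1$ and $g=\gcd(q_1,q_2)$. The three sides add up to zero, so
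\begin{equation}\label{equ:defect}
\Big|\sum_k\frac{a_k}{q_k}\Big|\leq\frac{B_0+B_1+B_2}{N^2},\qquad\Big|\sum_k\frac{b_k}{q_k}\Big|\leq\frac{L(B_0+B_1+B_2)}N.
\end{equation}
A triangle is of \emph{type I} if $\sum b_k/q_k=0$. It is of \emph{type II} if $\sum b_k/q_k\neq0$ and $\sum a_k/q_k=0$. It is of \emph{type III} if neither sum vanishes. We split $\Sigma=\Sigma_{\rm I}+\Sigma_{\rm II}+\Sigma_{\rm III}$ accordingly.

\begin{Lem}\label{lem:types}
\begin{enumerate}
\item In a triangle of type II, both $q_1/g$ and $q_2/g$ divide $q_0$, and
$$g\min\{B_1,B_2\}\leq4Lh_1h_2/N,\qquad h_0h_1h_2\geq N^2/(18L^2).$$
\item In a triangle of type III,
$$g\min\{B_1,B_2\}\leq3h_0h_1h_2/N^2.$$
\end{enumerate}
In particular, if $18L^2Q^3<N^2$, then every triangle is of type I.
\end{Lem}

\begin{proof}
(1) The fractions $a_k/q_k$ are reduced and add up to zero. So each $q_k$ divides the least common multiple of the other two. This proves the divisibility claim. It also shows that $\ell=q_1q_2/g$ is the least common multiple of all three, and that $\ell^2\leq q_0q_1q_2$.

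The errors $\beta_k$ made in approximating the time differences by $a_k/q_k$ add up to zero, and $B_k=\max\{1,N^2|\beta_k|\}$. So each $B_k$ is at most the sum of the other two. As $\sum b_k/q_k$ is a nonzero multiple of $1/\ell$, \eqref{equ:defect} gives
$$1/\ell\leq4L\max\{B_1,B_2\}/N,\qquad1/\ell\leq3L\max_kB_k/N.$$
The first inequality is the first claim. The second claim follows from the second inequality, since $\max_kB_k^2\leq2B_0B_1B_2$.

(2) The integer $q_0q_1q_2\sum a_k/q_k$ is nonzero and divisible by $g$. So $g\leq q_0q_1q_2(B_0+B_1+B_2)/N^2$. Now use $B_k\min\{B_1,B_2\}\leq B_0B_1B_2$ for each $k$.
\end{proof}

\subsection{Triangles of type I}
Here the rational approximations can be separated from the errors. This allows us to apply Lemma \ref{lem:sieve} at a much finer scale.

\begin{Prop}\label{prop:I}
We have $\Sigma_{\rm I}\lesssim S$.
\end{Prop}

\begin{proof}
Type I is preserved by permutations of the vertices. So, at the cost of a factor $3$, we may restrict to triangles in which $h_{ij}$ is the smallest of the three values of $h$. For these,
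$$\kappa_{vi}\kappa_{ij}\kappa_{jv}\leq h_{ij}^{-1}w_iw_j,\qquad w_i:=\kappa_{vi}^{1/2}.$$

Fix $v$. For each neighbor $i\in A_1$ of $v$, write
$$x_i-x_v=\frac{b_{iv}}{q_{iv}}+\xi_i,\qquad\theta_i:=\frac{b_{iv}}{q_{iv}}+\frac{\xi_i}{N^2},$$
so that $|\xi_i|\leq LQ/N$. We claim that the $\theta_i$ are $N^{-3}$-separated modulo one. If the fractions attached to $i\neq j$ differ modulo one, they differ by at least $Q^{-2}$, and the claim follows from \eqref{equ:range}. If they agree modulo one, then $|\xi_i-\xi_j|\geq\|x_i-x_j\|\geq1/N$, and the claim follows again.

If $(v,i,j)$ is of type I, then $b_{iv}/q_{iv}-b_{jv}/q_{jv}=b_{ij}/q_{ij}$. Therefore
$$\|q_{ij}(\theta_i-\theta_j)\|\leq N^{-2}|q_{ij}(x_i-x_j)-b_{ij}|\leq Lh_{ij}N^{-3}.$$
For dyadic $H\leq2Q$, apply Lemma \ref{lem:sieve} with $M=N^3$ and with $LH$ in place of $H$. Since $(\sum w_i)^2\leq N\sum w_i^2$, the sum of $w_iw_j$ over the pairs as above with $h_{ij}\leq H$ is $\lesssim H\sum w_i^2$. So the triangles with this $v$ contribute $\lesssim\sum_iw_i^2=\sum_{i\in A_1}\kappa_{vi}$. Summing over $v$ completes the proof.
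\end{proof}

\subsection{Triangles of type II}

\begin{Prop}\label{prop:II}
We have $\Sigma_{\rm II}\lesssim SQ^3/N^2$.
\end{Prop}

\begin{proof}
Fix $v$ and $i$, and hence $q_0$. Fix dyadic $H_1,H_2\leq2Q$. We count the indices $j$ that complete a triangle of type II with $H_k/2<h_k\leq H_k$ for $k=1,2$. By Lemma \ref{lem:types}(1),
$$g\leq g\min\{H_1/q_1,H_2/q_2\}\lesssim H_1H_2/N,$$
and $q_1/g$ and $q_2/g$ divide $q_0$. So there are $\lesssim H_1H_2/N$ possible pairs $(q_1,q_2)$. For each pair, Lemma \ref{lem:bohr}(2) leaves $\lesssim H_1H_2/N$ possible points $x_j$. The sum of $\kappa_{ij}\kappa_{jv}$ over these $j$ is thus $\lesssim(H_1H_2)^{3/2}/N^2\ll Q^3/N^2$. Multiply by $\kappa_{vi}$ and sum over $v$, $i$, $H_1$ and $H_2$.
\end{proof}

\subsection{Triangles of type III}
We group the third vertices according to their time. The points in one group satisfy two congruence conditions, and a typical further neighbor imposes a third.

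\begin{Prop}\label{prop:III}
Fix $\e>0$ and put $V=N^{-\e}W$. If $V\geq\max\{1,(Q^2/N)^{2/3}\}$ and $N$ is large in terms of $\e$, then
$$\Sigma_{\rm III}\lesssim\frac{SQ^2}{N\sqrt V}.$$
\end{Prop}

\begin{proof}
By the hypothesis, \eqref{equ:range} and the bound $\#A\leq N$,
\begin{equation}\label{equ:V}
3Q^3/N^2\leq V\leq N/Q.
\end{equation}
Fix $v,i\in A_1$ and a time $\tau$. Let $Y$ be the set of $j\in A_1$ with $t_j=\tau$ for which $(v,i,j)$ is a triangle of type III, and suppose that $Y$ is nonempty. The numbers $q_1,q_2,h_1,h_2$ are the same for all $j\in Y$. By Lemma \ref{lem:basic}(2) it suffices to prove that
\begin{equation}\label{equ:Y}
\#Y\lesssim\frac{Q\sqrt{h_1h_2}}{N\sqrt V}.
\end{equation}

Lemma \ref{lem:types}(2) gives
\begin{equation}\label{equ:gamma}
1\leq\gamma:=g\min\{B_1,B_2\}\leq3Qh_1h_2/N^2.
\end{equation}
In particular $h_1,h_2\geq N^2/(3Q^2)$, so both $h_1/h_2$ and $h_2/h_1$ are at most $3Q^3/N^2\leq V$. Put $R_k=N/h_k$ and $\mu=\sqrt{V/(R_1R_2)}$. Then $\mu R_1\geq1$ and $\mu R_2\geq1$. By \eqref{equ:V} we also have $\mu\leq1$.

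Call $q$ \emph{exceptional} if it divides $j_1q_1+j_2q_2$ for some $(j_1,j_2)\neq(0,0)$ with $|j_1|\leq\mu R_1$ and $|j_2|\leq\mu R_2$. None of these integers vanishes. Indeed, if one did, then $q_2/g\leq R_1$ and $q_1/g\leq R_2$. This would give $\gamma\geq h_1h_2/N$, contrary to \eqref{equ:gamma}. There are at most $9V$ pairs $(j_1,j_2)$, and each integer has absolute value at most $2N$. By the divisor bound there are $\lesssim V$ exceptional values of $q$.

Since $Y\subset A_1$, we have
\begin{equation}\label{equ:degree}
\tfrac12Q^{1/2}W\,\#Y\leq\sum_{j\in Y}\sum_{l\in A}\kappa_{jl}.
\end{equation}
Put $H_0=(V^2Q)^{1/3}$. By Lemma \ref{lem:basic}(1), the pairs with $q_{jl}$ exceptional contribute $\lesssim VQ^{1/2}\#Y$ to the right-hand side. The pairs with $h_{jl}\leq H_0$ contribute $\lesssim H_0^{3/2}\#Y=VQ^{1/2}\#Y$. As $V=N^{-\e}W$, the remaining pairs contribute at least $\frac14Q^{1/2}W\,\#Y$.

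Fix an index $l$ that occurs in a remaining pair. The numbers $q_3=q_{jl}$ and $h_3=h_{jl}$ are the same for all its neighbors $j\in Y$. Here $q_3$ is not exceptional and $H_0<h_3\leq Q$. Lemma \ref{lem:bohr}(3), with $H_k=h_k$, together with \eqref{equ:gamma} gives
$$\sum_{j\in Y}\kappa_{jl}\lesssim h_3^{-1/2}\Big(\frac{h_1h_2h_3}{\mu N^2}+\gamma\Big)\ll\frac{h_1h_2Q^{1/2}}{N^2}\Big(\frac1\mu+\Big(\frac Q{H_0}\Big)^{1/2}\Big).$$
There are at most $\#A=QW$ indices $l$, so
$$\#Y\lesssim\frac{Qh_1h_2}{N^2}\Big(\frac1\mu+\Big(\frac QV\Big)^{1/3}\Big).$$
By \eqref{equ:V} and \eqref{equ:range} we have $Q^8V\leq NQ^7\leq N^6$. This is equivalent to the first inequality in
$$\Big(\frac QV\Big)^{1/3}\leq\frac N{Q\sqrt V}\leq\frac N{\sqrt{Vh_1h_2}}=\frac1\mu.$$
Hence \eqref{equ:Y} holds.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:level} and \ref{thm:one}}

\begin{proof}[Proof of Theorem \ref{thm:level}]
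We may assume that $N$ is large in terms of $\e$. Suppose first that $\lambda\geq N^{1/3+\e}$. Then $18L^2Q^3<N^2$, so every triangle is of type I. By \eqref{equ:lowerSigma} and Proposition \ref{prop:I} we get $W\lesssim1$. That is, $\#A\lesssim Q\ll N^2\lambda^{-4}$.

For general $\lambda$, suppose that $V=N^{-\e}W$ is at least $\max\{1,(Q^2/N)^{2/3}\}$. Then \eqref{equ:lowerSigma}, Propositions \ref{prop:I}, \ref{prop:II} and \ref{prop:III}, and \eqref{equ:V} give
$$N^\e V=W\lesssim1+\frac{Q^3}{N^2}+\frac{Q^2}{N\sqrt V}\ll V.$$
This is impossible for large $N$. Therefore $\#A\leq N^\e(Q+Q^{7/3}N^{-2/3})$. Substituting $Q=C_1N^2\lambda^{-4}$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Theorem \ref{thm:lower} with $D=2$ gives $\alpha_1(s)\geq2-4s$ in both cases, which recovers the lower bound of \cite{EL22}. By Theorem \ref{thm:level},
$$\cN_1(N,N^\sigma)\lesssim\begin{cases}N^{2-4\sigma}&\text{if }\sigma>1/3,\\ N^{4-28\sigma/3}&\text{if }\sigma\leq1/3.\end{cases}$$
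The upper bounds follow from Lemma \ref{lem:upper}, on letting $\sigma$ increase to $s$. Finally, a set of Hausdorff dimension less than one is Lebesgue null, and $u(x,0)=f(x)$ almost everywhere.
\end{proof}

\end{document}
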